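\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}

\begin{document}
\title{The Milnor Number and Symplectic Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all Liouville fillings of the link of an isolated singularity $uv=g(z_1,\dots,z_{n-1})$, $n\ge3$, have the Euler characteristic of the Milnor fiber. As an application, we show that every Weinstein filling is diffeomorphic to the Milnor fiber if $n=3$, or if $n\ne15,31,63$ is odd and the link is a homology sphere. This includes Ustilovsky's exotic contact spheres in those dimensions. It also follows that the contact link of such a singularity determines its Milnor number. The proof uses holomorphic curves of genus one.
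\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper studies the extent to which a contact manifold determines the topology of its symplectic fillings. The model result is due to Eliashberg, Floer and McDuff \cite{McD}: a Liouville filling of the standard sphere is diffeomorphic to a ball. It was extended to boundaries of subcritical domains in \cite{OV,BGZ}. Lazarev \cite{La} then proved that a contact manifold with $c_1=0$ determines the cohomology of its flexible fillings. He introduced asymptotically dynamically convex (ADC) contact structures, for which positive symplectic homology $SH^+$ is a contact invariant, and used the fact that $SH^+$ computes ordinary cohomology when $SH$ vanishes. He asked whether all Liouville fillings of an arbitrary ADC manifold have the same cohomology \cite[Problem 1]{La}. Zhou \cite{Z1,Z2} obtained positive answers, under topological assumptions on the filling, when $SH$ or a twisted version of it vanishes.

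Many of the basic ADC manifolds are links of singularities, for example Ustilovsky's spheres \cite{Us}. For these the method cannot work. The middle homology of a Milnor fiber is spanned by Lagrangian spheres, so its middle cohomology injects rationally into $SH$ and is not seen by $SH^+$. In dimension three, Ohta and Ono \cite{OO} classified the fillings of links of simple singularities using four-manifold techniques. In higher dimensions there are uniqueness results for unit cotangent bundles of tori \cite{BGM,GKZ} and for boundaries of certain hypersurface complements \cite{Z3}. Among links of singular points, the only case we have found in the literature is the ordinary double point of odd complex dimension \cite{KO,BSZ}. Here we treat the double suspension of an arbitrary isolated hypersurface singularity.

\subsection{Links of singularities}

Let $f:(\C^{n+1},0)\to(\C,0)$ have an isolated critical point. We write $Y_f$ for its link with the canonical contact structure, $W_f$ for its Milnor fiber and $\mu(f)$ for its Milnor number. We say that $f$ has \emph{type $cA$} if its Hessian has rank at least two. Equivalently, in suitable coordinates,
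\[
f=uv-g(z_1,\dots,z_{n-1}),
\]
where $g$ is an arbitrary isolated singularity. We assume $n\ge3$ throughout. Then all simple singularities have type $cA$. Singularities of type $cA$ are terminal, so their links are ADC \cite{Z1}, although we will not use this.

\begin{theorem}\label{thm:main}
If $f$ has type $cA$, then every Liouville filling $X$ of $Y_f$ satisfies
\[
\chi(X)=\chi(W_f)=1+(-1)^n\mu(f).
\]
\end{theorem}

\begin{remark}
There is no assumption on $c_1(X)$ or $\pi_1(X)$. Exactness is needed: for $f=uv-z_1z_2$ the small resolution is a strong filling with $\chi=2$, while $\chi(W_f)=0$. Some assumption on the singularity is also needed. The del Pezzo surface of degree six is a hyperplane section both of $(\PP^1)^3$ and of the flag threefold. The two complements fill the same link and have Euler characteristics $2$ and $0$; compare \cite{Ob}.
\end{remark}

For Weinstein fillings, and so for Stein fillings, this leads to a classification.

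\begin{theorem}\label{thm:diffeo}
Let $f$ have type $cA$ and let $X$ be a Weinstein filling of $Y_f$.
\begin{enumerate}
\item If $n=3$, then $X$ is diffeomorphic to $W_f$.
\item If $Y_f$ is a rational (respectively integral) homology sphere, then $X$ and $W_f$ have isomorphic rational (respectively integral) cohomology groups.
\item If $Y_f$ is an integral homology sphere and $n\ne15,31,63$ is odd, then $X$ is diffeomorphic to $W_f$. For $n=15,31,63$ there are at most two diffeomorphism types.
\end{enumerate}
\end{theorem}

Part (1) applies to $uv=g(z_1,z_2)$ for every reduced plane curve germ $g$. The case $g=z_1z_2$ is due to Kwon and Oba \cite{KO}. Part (3) applies to the Brieskorn spheres $\Sigma(2,2,a_2,\dots,a_n)$, in particular to Ustilovsky's spheres $\Sigma_p=\Sigma(2,\dots,2,p)$, where $n$ is odd and $p\equiv\pm1\bmod 8$. These have no flexible fillings for $p>1$ \cite{La}, and their Milnor fibers have unimodular intersection forms of arbitrarily large rank.

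We now outline the proof of Theorem \ref{thm:main}. Following McDuff's cut-and-paste method \cite{McD}, we embed $W_f$ in a projective conic bundle and replace it by $X$. Associativity of the quantum product expresses the diagonal of the resulting closed manifold in terms of components of broken conics. Intersecting this relation with the diagonal gives $\chi(X)$, up to known terms and the signed number of double points of these components. In dimension four such a number is controlled by the adjunction formula. Our main observation is that it vanishes in all dimensions. A sphere with a double point is a nodal elliptic curve, and so the double points are the zeros of the modular discriminant on a closed surface of genus one curves. Each of these curves meets a fixed divisor with trivial normal bundle exactly once. This trivializes the Hodge bundle, so the signed number of zeros is zero.

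The analysis of genus one curves that we need is due to Ionel \cite{Io} and Zinger \cite{Zi}. The idea that two squares in the equation should produce extra structure comes from the dilations of Seidel and Solomon \cite{SS}, but we use no Floer theory.

\subsection{Exotic contact structures}

Theorem \ref{thm:main} distinguishes contact structures and obstructs cobordisms between them.

\begin{corollary}\label{cor:mu}
Let $f$ have type $cA$ and let $f'$ be any isolated hypersurface singularity of the same dimension.
\begin{enumerate}
\item If $Y_{f'}$ and $Y_f$ are contactomorphic, then $\mu(f')=\mu(f)$.
\item If $Y_f$ is a rational homology sphere and there is a Weinstein cobordism from $Y_{f'}$ to $Y_f$, then $\mu(f')\le\mu(f)$.
\end{enumerate}
In particular, there is a Weinstein cobordism from $\Sigma_p$ to $\Sigma_q$ if and only if $p\le q$.
\end{corollary}

Part (1) contains the theorems of Ustilovsky \cite{Us} and Uebele \cite{Ue} distinguishing the manifolds $\Sigma_p$ and $\Sigma(2,2,2,2l)$. It requires no computation of Reeb orbits.

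\subsection{Other contact manifolds}

We deduce Theorem \ref{thm:main} from a more general statement. Let $g(z_1,\dots,z_{n-1})$ be a polynomial of degree $d\ge1$ whose homogenization cuts out a smooth hypersurface $N\subset\PP^{n-1}$ transversely. A \emph{conic domain} is a Liouville domain
\[
W=\{uv=g(z)\}\cap\{|u|^2+|v|^2+|z|^2\le R^2\}
\]
with the Liouville form induced from $\C^{n+1}$, where the sphere of radius $R$ is transverse to $\{uv=g\}$.

\begin{theorem}\label{thm:conic}
If $W$ is a conic domain, then every Liouville filling $X$ of $\partial W$ has $\chi(X)=\chi(W)$.
\end{theorem}

Gluing a cobordism to a filling gives the following consequence.

\begin{corollary}\label{cor:cob}
If $C$ is a Liouville cobordism from $(Y,\xi)$ to the boundary of a conic domain $W$, then every Liouville filling of $(Y,\xi)$ has Euler characteristic $\chi(W)-\chi(C)$.
\end{corollary}

\begin{example}
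Let $P^{2n-2}$ be the $A_l$ Milnor fiber. A braid $\beta$ on $l+1$ strands acts on $P$ by Dehn twists and defines an open book $Y_\beta$. Multiplying $\beta$ by positive generators, we can reach a positive power of the full twist. Thus attaching critical handles to $Y_\beta$ produces a Brieskorn manifold $\Sigma(2,\dots,2,l+1,m)$ \cite{KvK}, which has type $cA$. So every Liouville filling of $Y_\beta$ has Euler characteristic $\chi(P)+(-1)^ne(\beta)$, where $e(\beta)$ is the exponent sum.
\end{example}

\begin{example}
Let $K\subset\mathbb R^{n-1}$ be a compact connected smooth domain and let $M=\partial(K\times D^2)$. Approximate a defining function of $K$ by a generic real polynomial $g$. Then $M$ is a component of the fixed set of $(u,v,z)\mapsto(\bar v,\bar u,\bar z)$ on $\{uv=g\}$, and hence an exact Lagrangian in a conic domain. So every Liouville filling of $ST^*M$ has Euler characteristic $\chi(M)$.
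\end{example}

Section \ref{sec:back} collects background material. In Section \ref{sec:comp} we compactify a filling and state our main technical result, Theorem \ref{thm:double}. In Section \ref{sec:app} we use it to prove the results above, and in Section \ref{sec:one} we prove it. Section \ref{sec:open} lists what remains open.

\section{Background}\label{sec:back}

\subsection{Milnor fibers}\label{ssec:milnor}

The link $Y_f$ is $(n-2)$-connected and $W_f$ is homotopy equivalent to a wedge of $\mu(f)$ spheres of dimension $n$ \cite{Mi}. The contact structure on $Y_f$ depends only on the analytic type of the singularity \cite{Va}.

Let $f=uv-g_0$ have type $cA$. By finite determinacy \cite{AGV}, we may assume that $g_0$ is a polynomial of large degree with generic top degree part. Choose a small radius $R$ and then $0<\epsilon\ll R$. The projective hypersurface defined by $g=g_0-\epsilon$ is smooth. The associated conic domain is $W_f$, and its boundary is contactomorphic to $Y_f$ by Gray stability.

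\subsection{Gromov--Witten invariants}

Let $(Z^{2n},\omega)$ be a closed symplectic manifold. We use the same letter for a cycle and its Poincar\'e dual. For $0\ne A\in H_2(Z;\Z)$ there are genus zero Gromov--Witten classes
\[
\mathrm{GW}_{A,k}\in H_{2n-6+2c_1(A)+2k}(Z^k;\Q).
\]
We write $\langle a_1,\dots,a_k\rangle_A$ for their values on rational cohomology classes. We set $\langle a,b,c\rangle_0=\int abc$ and define $(a*b)_A$ by $\int(a*b)_A\,c=\langle a,b,c\rangle_A$. Let $J$ be any compatible almost complex structure. We use the following properties; see \cite{FO,Hi}, and \cite{MS} for the semipositive case.

\begin{itemize}
\item[(G1)] $\mathrm{GW}_{A,k}$ comes from the homology of any neighborhood of the image of the evaluation map on the space of stable $J$-holomorphic maps.
\item[(G2)] Over an open subset of $Z^k$ above which all stable maps are regular and have no automorphisms, $\mathrm{GW}_{A,k}$ is the image of the fundamental class of the moduli space.
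\item[(G3)] If $c\in H^2(Z)$, then $\langle a_1,\dots,a_k,c\rangle_A=c(A)\langle a_1,\dots,a_k\rangle_A$.
\item[(G4)] The quantum product is associative and graded commutative. In particular, for $c\in H^2(Z)$,
\[
\sum_{A_1+A_2=A}\langle a,b,(c*c)_{A_2}\rangle_{A_1}
=\sum_{A_1+A_2=A}\langle a,c,(b*c)_{A_2}\rangle_{A_1}.
\]
\end{itemize}

\subsection{Simple curves}

In genus one we use no virtual classes, only the following three facts.

\begin{theorem}[Transversality \cite{MS,CM,OZ}]\label{thm:trans}
Let $O\subset Z$ be open and fix a compatible almost complex structure on $Z$. For a generic compatible $J$ that agrees with it outside $O$, all simple curves $\phi$ with smooth connected domain that meet $O$ are regular. On the corresponding spaces of pointed curves, each of the conditions $d\phi(q)=0$ and $\phi(q_1)=\phi(q_2)$, where $q_1\ne q_2$, is cut out transversely, in real codimension $2n$.
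\end{theorem}

\begin{theorem}[Compactness \cite{Io,Zi}]\label{thm:zinger}
Suppose that $J$-holomorphic maps from smooth tori converge to a stable map which contracts a subcurve of arithmetic genus one and has exactly one non-constant component. Then the derivative of that component vanishes at the node leading to the contracted subcurve.
\end{theorem}

\begin{theorem}[Gluing \cite{FO,Pa}]\label{thm:glue}
Near a regular stable map with one node and no automorphisms, the moduli space is homeomorphic to the product of the nodal stratum and a disk in $\C$. The second coordinate is the smoothing parameter of the node, and the homeomorphism respects the standard orientations. The same holds after imposing a constraint at a marked point that is transverse on the nodal stratum.
\end{theorem}

\section{Compactified fillings}\label{sec:comp}

Throughout this section $W$ is a conic domain and $X$ is a Liouville filling of $\partial W$.

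\subsection{Construction}

Let $Z_0$ be the blow-up of $\PP^{n-1}\times\PP^1$ along $N\times\{0\}$. Let $J_0$ be its complex structure and $\pi:Z_0\to\PP^{n-1}$ the projection. We consider three divisors:
\begin{itemize}
\item $D=\PP^{n-1}\times\{\infty\}$, which has trivial normal bundle;
\item $D'$, the proper transform of $\PP^{n-1}\times\{0\}$, which has normal bundle $\mathcal O(-d)$;
\item $H$, the preimage of the hyperplane at infinity.
\end{itemize}
Their complement is the affine variety $V=\{uv=g\}$, where $u$ is the coordinate on $\PP^1$. The fibers of $\pi$ away from $N$ are spheres. Their class $F$ has $c_1(F)=2$. A fiber over $N$ has two components, one meeting $D$ and the other meeting $D'$. Each has normal bundle $\mathcal O^{n-2}\oplus\mathcal O(-1)$.

The divisor $D+D'$ is $\pi$-ample, so $D+D'+kH$ is ample for large $k$. Hence there is an exhausting strictly plurisubharmonic function $\psi$ on $V$ whose K\"ahler form extends to a K\"ahler form on $Z_0$. Subtract a constant so that $\psi<-1$ on $W$. On $\{\psi\le1\}$, replace $\psi$ by its regularized maximum with a very small multiple of $|u|^2+|v|^2+|z|^2$. We obtain a K\"ahler form on $Z_0$ with a primitive on $V$ that restricts to a multiple of the Liouville form of $W$.

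After scaling $X$ and adding a piece of the symplectization, we may assume that $X$ and $W$ induce the same contact form on their boundaries. Set
\[
Z=(Z_0\setminus\operatorname{Int}W)\cup X .
\]
This is a closed connected symplectic manifold, and it is exact in the complement of $D\cup D'\cup H$. We have
\begin{equation}\label{eq:chi}
\chi(Z)-\chi(Z_0)=\chi(X)-\chi(W),
\end{equation}
and the following relations hold in $H^*(Z)$:
\begin{equation}\label{eq:rel}
D^2=0,\qquad DD'=0,\qquad D'^2=-d\,HD'.
\end{equation}

\subsection{Curves of low degree}

Fix $R_1>R$ and let
\[
Z_{std}=\pi^{-1}\big(\PP^{n-1}\setminus\{|z|\le R_1\}\big)\subset Z .
\]
Let $O$ be the complement of $\overline{Z}_{std}\cup D\cup D'$ in $Z$. We fix a compatible almost complex structure $J$ that equals $J_0$ outside $O$ and is generic in the sense of Theorem \ref{thm:trans}.

\begin{lemma}\label{lem:pos}
Let $\phi$ be a non-constant $J$-holomorphic map from a closed connected Riemann surface. Then $H\cdot\phi\ge0$. If $H\cdot\phi=0$, then the following hold.
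\begin{enumerate}
\item If $\phi$ meets $Z_{std}$ or is contained in its closure, then $\phi$ lies in a fiber of $\pi$.
\item $\phi$ is not contained in $D$ or $D'$, and the numbers $D\cdot\phi$ and $D'\cdot\phi$ are non-negative and not both zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\phi$ misses $Z_{std}$, then $H\cdot\phi=0$. The same is true if it lies in a fiber in $Z_{std}$. Suppose that $\phi(q)\in Z_{std}$ and that $\phi$ does not lie in the fiber through this point. The hyperplanes through $\pi(\phi(q))$ that miss $\{|z|\le R_1\}$ have no other common point. So one of them, say $L$, has the property that $\pi^{-1}(L)$ does not contain $\phi$. The divisor $\pi^{-1}(L)$ lies in the complex manifold $Z_{std}$ and is homologous to $H$ there. Positivity of intersections gives $H\cdot\phi>0$.

If $\phi$ is contained in $\overline Z_{std}$, it is a holomorphic curve in $Z_0$, and $H\cdot\phi$ is the degree of $\pi\circ\phi$. This proves the first assertion and (1).

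The class $H$ is ample on $D$ and on $D'$. So a curve with $H\cdot\phi=0$ lies in neither, and it meets both non-negatively. If both intersection numbers vanish, then $\phi$ misses $D\cup D'$. It then misses $H$ by (1), because every component of a fiber meets $D\cup D'$. This contradicts the exactness of $Z\setminus(D\cup D'\cup H)$.
\end{proof}

We say that a class $A$ has \emph{type $(i,j)$} if $H\cdot A=0$, $D\cdot A=i$ and $D'\cdot A=j$. Thus $F$ has type $(1,1)$.

\begin{corollary}\label{cor:curves}\
\begin{enumerate}
\item If $F=A_1+A_2$, where $A_1,A_2$ are represented by non-constant stable maps, then one class has type $(1,0)$ and the other has type $(0,1)$.
\item A stable map in class $F$ meets $D'$ in exactly one point. If it meets $Z_{std}$, then its image is a fiber of $\pi$.
\item A stable map of any genus and of type $(1,0)$ has exactly one non-constant component. This component is simple and regular, and it meets $D$ once, transversely. If it misses $O$, it is an embedded sphere in a fiber.
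\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:pos} to each component. In (3), a component with $D\cdot\phi=1$ cannot be a multiple cover. If it meets $O$, it is regular by the choice of $J$. Otherwise it lies in $\overline Z_{std}$, so it is a component of a singular fiber. This is regular because its normal bundle is $\mathcal O^{n-2}\oplus\mathcal O(-1)$.
\end{proof}

\subsection{Decomposition of the diagonal}

Let $i:D'\to Z$ be the inclusion. The variety
\[
\{(x,x')\in H\times H:\pi(x)=\pi(x')\}
\]
has complex dimension $n$ and exactly one irreducible component of that dimension. Let $\Theta\in H_{2n}(Z\times Z)$ be its fundamental class. We write $\Theta(a,b)$ for its value on $a\otimes b$. Since $D$ and $D'$ are sections of $\pi$,
\begin{equation}\label{eq:theta}
\Theta(a,D)=\Theta(a,D')=\int aH .
\end{equation}

\begin{lemma}\label{lem:F}
For $a,b\in H^*(Z;\Q)$ and $\alpha,\beta\in H^*(D';\Q)$ we have
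\[
\langle a\rangle_F=\int_Za,\qquad
\langle i_*\alpha,i_*\beta\rangle_F=\int_{D'}\alpha\beta,\qquad
\langle a,b,HD'\rangle_F=\Theta(a,b).
\]
\end{lemma}

\begin{proof}
The class $\mathrm{GW}_{F,1}$ has degree $2n$. By Corollary \ref{cor:curves}, the only curves that meet the union of the smooth fibers in $Z_{std}$ are those fibers, and they are regular. So $\mathrm{GW}_{F,1}=[Z]$ by (G2).

Intersecting $\mathrm{GW}_{F,2}$ with $D'\times D'$ gives a class in $H_{2n-2}(D'\times D';\Q)$. Each curve meets $D'$ in a single point. By (G1) this class comes from a tubular neighborhood of the diagonal of $D'$, so it is a multiple of that diagonal. The multiple is $\langle \mathrm{pt},D'\rangle_F=1$.

A curve that meets $H\cap D'$ is a fiber in $H$. By (G1), the class $(a,b)\mapsto\langle a,b,HD'\rangle_F$ in $H_{2n}(Z\times Z;\Q)$ comes from a regular neighborhood of the variety defining $\Theta$. So it equals $m\Theta$ for some $m\in\Q$. Take $a=i_*\ell$, where $\ell\subset D'$ is a line, and take $b=D'$. Then \eqref{eq:theta}, (G3) and the second formula give $m=\langle i_*\ell,HD'\rangle_F=1$.
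\end{proof}

For a class $B$ of type $(1,0)$, set
\[
\gamma_B=(D'*D')_{F-B}\in H^{2c_1(B)}(Z;\Q).
\]
The sums below run over all such $B$. They are finite by Gromov compactness.

\begin{proposition}\label{prop:diag}
For all $a,b\in H^*(Z;\Q)$,
\begin{gather}
\int ab+\sum_B\langle a,b,\gamma_B\rangle_B
=\langle aD',b\rangle_F+\langle a,bD'\rangle_F+d\,\Theta(a,b),\label{eq:diag}\\
\sum_B\langle a,\gamma_B\rangle_B=\int a\,(D'-D+dH).\label{eq:sweep}
\end{gather}
\end{proposition}

\begin{proof}
Apply (G4) with $A=F$ and $c=D'$. By (G1) and Corollary \ref{cor:curves}, in each non-zero term either one of $A_1,A_2$ is zero, or their types are $(1,0)$ and $(0,1)$. By (G3), an invariant of type $(1,0)$ with an insertion $D'$ vanishes. Hence (G4) reads
\[
\langle ab\rangle_F+\sum_B\langle a,b,\gamma_B\rangle_B+\langle a,b,D'^2\rangle_F
=\langle aD',b\rangle_F+\langle a,bD'\rangle_F .
\]
Now \eqref{eq:rel} and Lemma \ref{lem:F} give \eqref{eq:diag}. Setting $b=D$ in \eqref{eq:diag} and using (G3), \eqref{eq:rel} and \eqref{eq:theta}, we get
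\[
\int aD+\sum_B\langle a,\gamma_B\rangle_B=\int aD'+d\int aH .\qedhere
\]
\end{proof}

Let $\Delta\in H^{2n}(Z\times Z;\Q)$ be the class of the diagonal. We write $\langle\Delta,\gamma\rangle_B$ for the value of $\mathrm{GW}_{B,3}$ on $\Delta\otimes\gamma$. The following is our main technical result. It is proved in Section \ref{sec:one}.

\begin{theorem}\label{thm:double}
If $B$ has type $(1,0)$ and $\gamma\in H^{2c_1(B)}(Z;\Q)$, then
\[
\langle\Delta,\gamma\rangle_B=\big\langle c_{n-1}(Z)-2D\,c_{n-2}(Z),\gamma\big\rangle_B .
\]
\end{theorem}

\section{Applications}\label{sec:app}

In this section we deduce the results of the Introduction from Theorem \ref{thm:double}.

\begin{proof}[Proof of Theorems \ref{thm:conic} and \ref{thm:main}]
Equation \eqref{eq:diag} is an equality in $H_{2n}(Z\times Z;\Q)$. We evaluate it on $\Delta$. The term $\int ab$ gives $\chi(Z)$. The sum over $B$ is computed by Theorem \ref{thm:double} and \eqref{eq:sweep}. Next, we have
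\[
(D'\otimes1)\Delta=(1\otimes D')\Delta=(i\times i)_*\Delta_{D'}.
\]
So by Lemma \ref{lem:F}, each of the first two terms on the right gives $\chi(D')=n$. Therefore
\begin{equation}\label{eq:final}
\chi(Z)=2n+d\,\Theta\cdot\Delta-\int_Z(D'-D+dH)\big(c_{n-1}(Z)-2D\,c_{n-2}(Z)\big).
\end{equation}
The right side depends only on an almost complex neighborhood of $D\cup D'\cup H$, and so it does not depend on $X$. Comparing with $X=W$ gives $\chi(Z)=\chi(Z_0)$. Theorem \ref{thm:conic} now follows from \eqref{eq:chi}, and Theorem \ref{thm:main} follows from Section \ref{ssec:milnor}.
\end{proof}

\begin{remark}
Formula \eqref{eq:final} can be checked directly for $Z_0$. There $\Theta$ is pulled back from $\PP^{n-1}\times\PP^{n-1}$, so $\Theta\cdot\Delta=0$. The class $D'-D+dH$ is represented by the divisor swept out by the components of singular fibers that meet $D$, and the integral equals $-\chi(N)$. We recover $\chi(Z_0)=2n+\chi(N)$.
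\end{remark}

For threefolds we need one more fact.

\begin{proposition}\label{prop:three}
If $n=3$ and $f$ has type $cA$, then every Weinstein filling $X$ of $Y_f$ has $H_2(X;\Z)=0$.
\end{proposition}

\begin{proof}
In the notation of Sections \ref{ssec:milnor} and \ref{sec:comp}, choose $R<R_1<R_2$ all sufficiently small before choosing $\epsilon$. Then $L=N\cap\{|z|=R_2\}$ is the link of the plane curve singularity $g_0$. Its components $L_1,\dots,L_r$ have positive pairwise linking numbers, because these are the intersection multiplicities of the branches. Let
\[
\overline X=Z\setminus\pi^{-1}\big(\PP^2\setminus\{|z|\le R_2\}\big),\qquad
\Omega=\overline X\setminus(D\cup D').
\]
For $X=W_f$, the set $\Omega=\{uv=g,\ |z|\le R_2\}$ is the Thom--Sebastiani model of the Milnor fiber, and it deformation retracts to $W_f$. By excision, $H_*(\Omega,X)=0$ for every $X$.

The divisors $D$ and $D'$ meet $\overline X$ in $4$-balls. So $H_2(X)$ is the subgroup of $H_2(\overline X)$ on which $D$ and $D'$ both vanish, and $H^4(\overline X)=H^4(X)=0$. By duality, $H_2(\partial\overline X)\to H_2(\overline X)$ is onto. The manifold $\partial\overline X$ is the blow-up of $S^3\times\PP^1$ along $L\times\{0\}$. Thus $H_2(\overline X)$ is generated by $F$ and by classes $B_1,\dots,B_r$, where $B_j$ is the component meeting $D$ of a fiber over $L_j$. It suffices to show that all $B_j$ are equal in $H_2(\overline X)$.

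For $B\in\{B_1,\dots,B_r\}$, let $\N_B$ be the space of $J$-holomorphic spheres in $\overline X$ in class $B$. We have $c_1(B)=1$. By Lemma \ref{lem:pos} and Corollary \ref{cor:curves}, $\N_B$ is a compact oriented surface. Its boundary is the union $L_B$ of those $L_j$ with $B_j=B$. The universal curve $E_B$ is a sphere bundle over $\N_B$, with a section that is mapped into the ball $D\cap\overline X$. So the image of $H_2(E_B)$ in $H_2(\overline X)$ is $\Z B$.

Let $e_B\in H^2(\overline X)$ be dual to $E_B$. Computing in $\partial\overline X$, we find that $e_B(B_j)$ is $-1$ if $B_j=B$ and is $0$ otherwise.

Suppose that $B\ne B'$ both occur. The evaluation maps of $E_B$ and $E_{B'}$ have disjoint images near $\partial\overline X$. Perturb them in the interior so that they are transverse. Their fiber product is a closed surface, whose class $S$ lies in both $\Z B$ and $\Z B'$. The number $S\cdot D$ is the intersection number of $\N_B$ and $\N_{B'}$ in the ball $D\cap\overline X$. This is the linking number $l>0$ of $L_B$ and $L_{B'}$. Therefore $lB=S=lB'$. Applying $e_B$ gives $l=0$, a contradiction.
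\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diffeo}]
Since $X$ is Weinstein, it has the homotopy type of an $n$-complex and $(X,Y_f)$ is $(n-1)$-connected. So $X$ is $(n-2)$-connected, $H_n(X)$ is free, and $H_{n-1}(X)$ is a quotient of $H_{n-1}(Y_f)$. Theorem \ref{thm:main} says that $b_n(X)-b_{n-1}(X)=\mu(f)$. This proves (2).

In cases (1) and (3) we have $H_{n-1}(X)=0$, using Proposition \ref{prop:three} for (1). So $X$ and $W_f$ are both obtained from a ball by attaching $\mu(f)$ handles of index $n$. By Wall \cite{Wa}, such a handlebody is determined by its intersection form and by the function $\alpha:H_n\to\pi_{n-1}(SO(n))$ recording normal bundles of embedded spheres. Since $n$ is odd, the intersection form is alternating. It is therefore determined by the rank $\mu(f)$ of $H_n$ and by its cokernel $H_{n-1}(Y_f)$.

The tangent bundle is complex and $\pi_{n-1}(U(n))=0$ for odd $n$. Hence $\alpha$ takes values in the kernel of $\pi_{n-1}(SO(n))\to\pi_{n-1}(SO)$. This kernel is zero for $n=3,7$, which proves (1) and these cases of (3).

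For other odd $n$ the kernel is $\Z/2$, and $\alpha$ is a quadratic refinement of the intersection form. In case (3) the form is unimodular, so the handlebody is determined by $\mu(f)$ and the Arf invariant of $\alpha$. Its boundary is the standard sphere or the Kervaire sphere according to the value of this invariant. These two spheres are not diffeomorphic for $n\ne3,7,15,31,63$ \cite{Br,HHR}. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mu}]
For (1), apply Theorem \ref{thm:main} to $X=W_{f'}$. For (2), let $X$ be the union of $W_{f'}$ and the cobordism. The cobordism has no handles of index $n+1$, so $H_n(W_{f'})\to H_n(X)$ is injective. By Theorem \ref{thm:diffeo}(2), $b_n(X)=\mu(f)$. Finally, the Milnor fiber of $\Sigma_p$ is a linear plumbing of $p-1$ copies of $T^*S^n$, and it can be lengthened by attaching Weinstein handles.
\end{proof}

\section{Double points and curves of genus one}\label{sec:one}

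We now prove Theorem \ref{thm:double}. Fix a class $B$ of type $(1,0)$. By Corollary \ref{cor:curves}, the unparametrized $J$-holomorphic spheres in class $B$ form a closed oriented manifold of dimension $2n-6+2c_1(B)$.

By Thom's theorem, after multiplying $\gamma$ by a positive integer, we may represent it by a smooth map $\kappa:G\to Z$ from a closed oriented manifold. We choose $\kappa$ transverse to all evaluation maps considered below. Let $\N$ be the space of triples $(\phi,p,x)$, where $\phi$ is a sphere in class $B$, $p$ is a point of its domain, $x\in G$, and $\phi(p)=\kappa(x)$. This is a closed oriented manifold of dimension $2n-4$.

Spheres that miss $O$ are embedded, and Theorem \ref{thm:trans} applies to all others. Counting dimensions, we obtain the following.
\begin{itemize}
\item[(a)] Every sphere in $\N$ is immersed. Indeed, elements of $\N$ together with a point where $d\phi$ vanishes form a manifold of dimension $(2n-4)+2-2n<0$.
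\item[(b)] Elements of $\N$ together with two points $q_1\ne q_2$ such that $\phi(q_1)=\phi(q_2)$ are cut out transversely, in dimension $(2n-4)+4-2n=0$.
\item[(c)] In (b) we never have $p=q_1$ or $p=q_2$, since such configurations have dimension $-2$.
\end{itemize}
By (a) and compactness of $\N$, the points $q_1,q_2$ in (b) cannot approach each other, so the set in (b) is finite. Interchanging $q_1$ and $q_2$ preserves signs. Let $\delta$ be the signed number of unordered solutions. Theorem \ref{thm:double} follows from the next two lemmas.

\subsection{The double point formula}

\begin{lemma}
$\langle\Delta,\gamma\rangle_B=\langle c_{n-1}(Z)-2D\,c_{n-2}(Z),\gamma\rangle_B+2\delta$.
\end{lemma}

\begin{proof}
Let $E\to\N$ be the bundle of domain spheres, $T$ its vertical tangent bundle, and $\mathrm{ev}:E\to Z$ the evaluation map. The stable map spaces with marked points differ from the fiber powers of the universal sphere only along the loci where points collide. So by (G2), $\mathrm{ev}$ represents the class $a\mapsto\langle a,\gamma\rangle_B$. Similarly, $\langle\Delta,\gamma\rangle_B$ is the intersection number of
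\[
\mathrm{ev}\times\mathrm{ev}:E\times_\N E\to Z\times Z
\]
with the diagonal.

The preimage of the diagonal consists of the points in (b), which contribute $2\delta$, and of the fiberwise diagonal $E$. The normal bundle of $E$ in $E\times_\N E$ is $T$. The normal derivative along $E$ is $d\phi:T\to\mathrm{ev}^*TZ$, which is complex linear and is injective by (a). So $E$ contributes the Euler number of the excess bundle, namely
\[
\int_Ec_{n-1}(\mathrm{ev}^*TZ/T).
\]

Each sphere meets $D$ once, transversely. Thus $\sigma=\mathrm{ev}^{-1}(D)$ is a section of $E$. Its normal bundle $T|_\sigma$ is pulled back from that of $D$, and so is trivial. The class $c_1(T)-2\sigma$ vanishes on the fibers and on the section, so it is zero. Since $\sigma=\mathrm{ev}^*D$ and $D^2=0$, we get $c(T)^{-1}=1-2\,\mathrm{ev}^*D$. Hence
\[
c_{n-1}(\mathrm{ev}^*TZ/T)=\mathrm{ev}^*\big(c_{n-1}(Z)-2D\,c_{n-2}(Z)\big).\qedhere
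\]
\end{proof}

\subsection{Vanishing of the number of double points}

\begin{lemma}
$\delta=0$.
\end{lemma}

\begin{proof}
Let $\N_1$ be the space of tuples $(C,\phi,p,x)$, where $\phi:(C,p)\to Z$ is a one-pointed stable map of genus one in class $B$, the curve $C$ is irreducible, and $\phi(p)=\kappa(x)$. Thus $C$ is a smooth torus or a sphere with two points identified. By Corollary \ref{cor:curves} these maps are simple, so they have no automorphisms.

\emph{Step 1: $\N_1$ is an oriented surface.} The smooth tori are regular and form an oriented manifold of dimension $(2c_1(B)+2)-2c_1(B)=2$. The nodal elements are exactly the unordered solutions in (b). Regularity of the sphere and transversality in (b) say that these nodal maps are regular and that the constraint is transverse on the nodal stratum. By Theorem \ref{thm:glue}, each of them has a neighborhood on which the smoothing parameter $t$ is a coordinate. This coordinate is positively or negatively oriented according to the sign of the double point.

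\emph{Step 2: $\N_1$ is compact.} There are finitely many nodal elements, so it suffices to consider a Gromov limit of smooth tori. By Corollary \ref{cor:curves} the limit has exactly one non-constant component $C_0$.

If $C_0$ has arithmetic genus one, any other components would form contracted rational trees. These are unstable, since there is only one marked point. So in this case the limit lies in $\N_1$.

Otherwise $C_0$ is a smooth sphere, and stability leaves two possibilities. In the first, a contracted sphere carries $p$ and is attached to $C_0$ at two points. This is excluded by (c). In the second, a contracted subcurve of arithmetic genus one is attached to $C_0$ at one point $q$. Then $d\phi(q)=0$ by Theorem \ref{thm:zinger}. Mark $C_0$ at $p$, or at $q$ if $p$ lies on the contracted subcurve. This gives an element of $\N$ that is not immersed, which is excluded by (a).

\emph{Step 3: the discriminant.} Let $\mathbb E\to\N_1$ be the Hodge line bundle, with fiber $H^0(C,\omega_C)$. The modular discriminant is a section of $\mathbb E^{\otimes12}$. It is non-zero at smooth curves and vanishes to first order in $t$ at nodal curves. By Steps 1 and 2,
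\[
\delta=12\deg\mathbb E .
\]

\emph{Step 4: $\mathbb E$ is trivial.} Each $C$ has a unique point $o$ mapped to $D$. It is a smooth point of $C$, and $\phi$ is transverse to $D$ there. So $o$ varies continuously over $\N_1$, and $d\phi$ identifies $T_oC$ with a fiber of the normal bundle of $D$. On an irreducible curve of arithmetic genus one, a non-zero section of $\omega_C$ vanishes nowhere. Evaluation at $o$ therefore identifies $\mathbb E$ with the pullback of the conormal bundle of $D$, which is trivial. Hence $\delta=0$.
\end{proof}

\section{Open problems}\label{sec:open}

For general Liouville fillings we have determined only the Euler characteristic. So Lazarev's question remains open in that generality, even for links of type $cA$.

\medskip
\noindent\textbf{Problem 1:} If $f$ has type $cA$, is every Liouville filling of $Y_f$ homotopy equivalent to $W_f$?
\medskip

When $n$ is even, our argument computes a trace and does not see the signature. This is one reason that Theorem \ref{thm:diffeo}(3) is restricted to odd $n$.

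\medskip
\noindent\textbf{Problem 2:} If $n$ is even and $f$ has type $cA$, do all Weinstein fillings of $Y_f$ have the intersection form of $W_f$?
\medskip

The two squares in the equation provide the divisor that trivializes the Hodge bundle. Without them, the relation $\delta=12\deg\mathbb E$ involves a count of elliptic curves that might depend on the filling.

\medskip
\noindent\textbf{Problem 3:} Do all Weinstein fillings of a simply-connected ADC contact manifold have the same Euler characteristic?

\end{document}
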